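\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,enumerate,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\e}{\varepsilon}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Log-Gases with Many-Body Interactions]{Bulk Universality for Log-Gases with\\ Many-Body Interactions at All Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

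\begin{abstract}
We consider $N$ particles on the line which repel logarithmically at an arbitrary inverse temperature $\beta>0$ and are coupled in addition by a many-body mean-field interaction. If the mean-field force is H\"older continuous near a point, then the particles around that point converge to the $\Sine$ process. No convexity, smallness or analyticity is assumed, the macroscopic state need not be unique, and the energy is not averaged. The result covers Muttalib--Borodin ensembles for all $\beta$ and $\theta$. Our regularity condition is close to optimal: kernels of class $C^{1+\alpha}$ are admitted for every $\alpha>0$, whereas a kernel which is H\"older continuous of every order less than one can make the gas crystallize.
\end{abstract}

\maketitle

\section{Introduction}

Many models of mathematical physics lead to particles on the line with a joint density
\begin{align}\label{model}
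P_N(x)=\frac1{Z_N}\prod_{i<j}|x_i-x_j|^\beta\,e^{-\Phi_N(x)},\qquad x\in J^N,
\end{align}
where $J$ is an interval, $\beta>0$, and $\Phi_N$ is a symmetric function of order $N^2$. The choice $\Phi_N(x)=N\sum_iV(x_i)$ gives the $\beta$-ensembles. For quadratic $V$, Valk\'o and Vir\'ag \cite{VV} showed that the particles near a point of the bulk converge to a simple stationary point process, called $\Sine$. This limit is expected to depend on the exponent $\beta$ alone.

We study this question when $\Phi_N$ couples the particles to each other. Let us describe two families of examples. The first consists of the mean-field models with many-body interactions of \cite{BPS,BGK},
\begin{align}\label{manybody}
\Phi_N(x)=\sum_{r=1}^{r_0}N^{2-r}\sum_{i_1,\dots,i_r=1}^NW_r(x_{i_1},\dots,x_{i_r}),
\end{align}
with symmetric kernels $W_r$. They include the multi-trace matrix models. The second family are the ensembles of Muttalib \cite{Muttalib} and Borodin \cite{Borodin}, which originate in the theory of disordered conductors. At inverse temperature $\beta$ their density on $(0,\infty)^N$ is proportional to
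\begin{align}\label{MB}
\prod_{i<j}|x_i-x_j|^{\beta/2}\,|x_i^\theta-x_j^\theta|^{\beta/2}\prod_ix_i^a\,e^{-NV(x_i)},\qquad\theta>0.
\end{align}
In both cases the additional interaction is as large as the logarithmic one. In \eqref{manybody} it may destroy the convexity of the macroscopic energy, so that several macroscopic states can coexist.

We now recall what is known. For $\beta$-ensembles with sufficiently smooth potential and regular equilibrium measure, bulk universality is due to Bourgade, Erd\H os and Yau \cite{BEY}, Shcherbina \cite{Shcherbina}, and Bekerman, Figalli and Guionnet \cite{BFG}. Analytic translation invariant pair interactions were treated by G\"otze and Venker \cite{GV} for $\beta=2$ and by Venker \cite{Venker} for general $\beta$, provided that the external field is convex enough to dominate the interaction. In the same regime and for $\beta=2$, Schubert and Venker \cite{SV} obtained the empirical distribution of the unfolded spacings. Figalli and Guionnet \cite{FG} allow small many-body perturbations. For \eqref{manybody}, Borot, Guionnet and Kozlowski \cite{BGK} expand the partition function to all orders under analyticity, uniqueness of the equilibrium measure and local strict convexity. These expansions concern the macroscopic scale. Local results for \eqref{MB}, such as \cite{Borodin,Zhang}, use the determinantal structure at $\beta=2$.

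More recently, $\Sine$ has been characterized as the minimizer of a free energy \cite{EHL}, by the DLR equations of \cite{DHLM} in \cite{Assiotis,CL}, and by loop equations in \cite{BH,Loop}. To apply a characterization to a given model, one has to control that model down to the microscopic scale. For $\beta$-ensembles this control is provided by local laws such as \cite{BMP}, which compare the gas with a known equilibrium measure. To our knowledge, bulk universality has remained open for \eqref{manybody} at arbitrary coupling and for \eqref{MB} at general $\beta$.

Our main result, Theorem \ref{main}, settles both cases. Its hypothesis only concerns the force which $\Phi_N$ exerts on the particles near the point under consideration. The observation behind the proof is that $\Phi_N$ is almost linear under displacements which involve a small fraction of the particles. Its slope is random, and we never have to determine it. Such displacements suffice to compare each length scale with the next one, so no information on the macroscopic variational problem is needed.

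\section{Statement of Results}

Throughout, $\beta>0$ is fixed, $\Phi_N:J^N\to\R$ is symmetric and measurable, and $Z_N<\infty$. Let $I\subset J$ be a bounded open interval. We make the following assumption on the force.

\medskip
\noindent\textbf{(F)} There are $M<\infty$, $\alpha\in(0,1/2]$ and measurable functions $g_N:I\times J^N\to\R$, symmetric in the last $N$ variables, such that for all $N$:
\begin{enumerate}
\item $\Phi_N$ is $C^1$ as a function of any set of coordinates ranging over $I$, and $\partial_i\Phi_N(x)=Ng_N(x_i;x)$ whenever $x_i\in I$;
\item $|g_N(t;x)|\le M$ and $|g_N(t;x)-g_N(s;x)|\le M|t-s|^\alpha$;
\item $|g_N(t;x)-g_N(t;x')|\le M(k/N)^\alpha$ if $x'$ arises from $x$ by moving $k$ particles within $I$.
\end{enumerate}
\medskip

We write $\mu_N=N^{-1}\sum_i\delta_{x_i}$ for the empirical measure.

\begin{remark}[On the assumptions]\label{examples}
The model \eqref{manybody} satisfies (F) if each $\partial_1W_r$ is bounded and continuous on $I\times J^{r-1}$ and is H\"older continuous in the first variable, uniformly in the others. Indeed, take
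\[
g_N(t;x)=\sum_rr\int\partial_1W_r(t,s)\,d\mu_N^{\otimes(r-1)}(s).
\]
The kernels may depend on $N$ as long as the bounds do not. The ensemble \eqref{MB} is of this form, with
\[
h(s,t)=\log\frac{s^\theta-t^\theta}{s-t},\qquad W_2=-\frac\beta4h,\qquad W_1(t)=V(t)+\frac1N\Big(\frac\beta4h(t,t)-a\log t\Big).
\]
The function $h$ is smooth on $(0,\infty)^2$. If $\bar I\subset(0,\infty)$, then $\partial_sh$ and $\partial_s^2h$ are bounded on $I\times(0,\infty)$. Hence \eqref{MB} satisfies (F) for all $\beta,\theta>0$ as soon as $V'$ is H\"older continuous on $I$.
\end{remark}

All spaces of measures carry the vague topology. We regard $\mu_N$ as an element of the compact space of subprobability measures on $\R$. By $\Sine(\rho)$ we denote the $\Sine$ process dilated to have intensity $\rho$, and $\Sine(0)$ is the empty configuration.

\begin{theorem}\label{main}
Assume \textup{(F)}, and let $\mu_N$ converge in distribution to a possibly random measure $\mu$.
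\begin{enumerate}
\item Almost surely, $\mu$ has a continuous density $\rho$ on $I$.
\item Let $E_N\to E\in I$ and $\xi_N=\sum_i\delta_{N(x_i-E_N)}$. Then $(\mu_N,\xi_N)$ converges in distribution to $(\mu,\xi)$, where the conditional law of $\xi$ given $\mu$ is $\Sine(\rho(E))$. The correlation measures of $\xi_N$ of every order converge vaguely to those of $\xi$.
\end{enumerate}
\end{theorem}

\begin{remark}\noindent
\begin{enumerate}
\item The theorem applies equally along subsequences, and every subsequence has a further one along which $\mu_N$ converges. Thus under (F) alone, every local limit is a mixture of dilates of $\Sine$, and the only randomness in the dilation comes from the macroscopic state.
\item If $\mu$ is deterministic and $\rho(E)>0$, the theorem says that the points $N\rho(E)(x_i-E)$ converge to $\Sine(1)$. There is no condition on the support of $\mu$ or on its edges.
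\item We obtain no rate of convergence. Where $\rho(E)=0$, we do not identify the scale on which a non-trivial limit appears.
\end{enumerate}
\end{remark}

The next statement concerns a single realization of the gas. We formulate it for the unfolded particles, as in \cite{SV}. Let $G_\beta$ be the law of the distance to the next point under the Palm measure of $\Sine(1)$.

\begin{corollary}\label{spacings}
In Theorem \ref{main}, let $\mu$ be deterministic with distribution function $F$. Order the particles increasingly and put $\tilde x_i=NF(x_i)$. Then for every $[a,a']\subset I$ and every bounded continuous $\varphi$,
\[
\lim_{N\to\infty}\E\,\Big|\frac1N\sum_{i:\,x_i,x_{i+1}\in[a,a']}\varphi(\tilde x_{i+1}-\tilde x_i)-\mu([a,a'])\int\varphi\,dG_\beta\Big|=0.
\]
\end{corollary}

By Remark \ref{examples}, kernels with $1+\alpha$ derivatives are admissible. Slightly less than one derivative is not enough.

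\begin{theorem}\label{sharp}
For every $\beta>0$ there are a bounded even function $h$ on $\R$, H\"older continuous of every order less than one, and integers $N_j\to\infty$ with the following property. If $J=\R$ and
\[
\Phi_N(x)=N\sum_ix_i^2+\sum_{i,l}h(x_i-x_l),
\]
then $|N^{-1}\sum_le^{2\pi iNx_l}|\to1$ in probability along $N=N_j$.
\end{theorem}

In this example all but $o(N)$ of the points $Nx_l$ lie within $o(1)$ of one translate of $\Z$. The law $G_\beta$, in contrast, has no atoms, by the DLR equations of \cite{DHLM}. We leave open the borderline case of Lipschitz or $C^1$ kernels.

\medskip
The paper is organized as follows. Section \ref{sec_local} proves a local law. It uses loop equations in the form of a change of variables, as in \cite{Shcherbina,BLS}. Section \ref{sec_trans} shows that all local limits are stationary. This follows the method of Fr\"ohlich and Pfister \cite{FP}, which was adapted to the log-gas in \cite{CL}. Section \ref{sec_comp} identifies the limit. The comparison of gases conditioned on their exterior goes back to \cite{BEY} and is also used in \cite{Assiotis}, and the gain from convexity in the gaps is the mechanism of \cite{EHL}. Corollary \ref{spacings} and Theorem \ref{sharp} are proved in Section \ref{sec_rest}. The only result on log-gases which enters our proofs is the convergence of the Gaussian ensemble \cite{VV}.

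\section{A Local Law -- Proof of Theorem \ref{main} (1)}\label{sec_local}

Fix a compact interval $I_0\subset I$. The letter $C$ denotes constants which may depend on $\beta,M,\alpha,I,I_0$, and $\|\cdot\|_p$ is the norm of $L^p(P_N)$. For $E\in I_0$ define the random quantities
\begin{gather*}
m(z)=\int\frac{d\mu_N(t)}{t-z},\qquad b=b(E)=\frac{g_N(E;x)}\beta,\qquad Q_E(z)=(m(z)+b)^2,\\
\Lambda(E,\eta)=1+\sup_{r\ge\eta}\frac{\mu_N([E-r,E+r])}r.
\end{gather*}

Suppose that $x'$ arises from $x$ by moving $k$ particles within $I\cap[E-r,E+r]$. Integrating the gradient of $\Phi_N$ along the segment from $x$ to $x'$ and using (F), we find
\begin{align}\label{linear}
\Big|\Phi_N(x')-\Phi_N(x)-\beta bN\sum_i(x_i'-x_i)\Big|\le MN\big(r^\alpha+(k/N)^\alpha\big)\sum_i|x_i'-x_i|.
\end{align}
Here $b$ is evaluated at $x$. This linearization will be used three times.

Write $f[s,t]=(f(s)-f(t))/(s-t)$ and $f[t,t]=f'(t)$. If $f\in C_c^1(I)$ is real and $|f'|\le1/2$, then $T=\mathrm{id}+f$ is a diffeomorphism of $J$. Let it act on each coordinate. The law of $T^{-1}x$ has density $e^{\J_f}$ with respect to $P_N$, where
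\begin{align}\label{jacobian}
\J_f=\beta\sum_{i<j}\log(1+f[x_i,x_j])+\sum_i\log(1+f'(x_i))-\Phi_N(Tx)+\Phi_N(x).
\end{align}
The first order term of $\J_f$ is essentially $\beta N^2\A(f)$, where
\[
\A(f)=\frac12\iint f[s,t]\,d\mu_N(s)\,d\mu_N(t)-b\int f\,d\mu_N.
\]
The functional $\A$ is linear in $f$. For $f_z(t)=1/(t-z)$ it gives
\begin{align}\label{QA}
Q_E(z)=b^2-2\A(f_z).
\end{align}

\begin{lemma}\label{onescale}
Let $r\ge2/N$, and let $f\in C_c^1(I)$ be real, vanish outside $[E-r,E+r]$ and satisfy $|f'|\le r^{-2}$. Then, with $\Lambda=\Lambda(E,r)$,
\[
|\A(f)|\le C\,\frac{\Lambda^2+Y}{Nr}+Cr^\alpha\Lambda^{1+\alpha}
\]
for a random variable $Y\ge0$ with $\E e^Y\le3$.
\end{lemma}

\begin{proof}
Let $\tau=\pm r/N$, so that $|\tau f'|\le1/2$ and $|\tau f|\le1/N$. At most $Nr\Lambda$ particles lie in $[E-r,E+r]$. If $x_i$ is one of them, then $|f[x_i,x_j]|\le C/(r\max(r,|x_j-E|))$ for every $j$. If neither $x_i$ nor $x_j$ is, then $f[x_i,x_j]=0$. A dyadic summation gives $\sum_j\max(r,|x_j-E|)^{-2}\le CN\Lambda/r$. Hence
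\[
\tau^2\sum_{i,j}f[x_i,x_j]^2\le C\Lambda^2,\qquad|\tau|\sum_i|f'(x_i)|\le\Lambda.
\]
In \eqref{jacobian} we use $\log(1+u)\ge u-u^2$ for $|u|\le1/2$, and \eqref{linear} with $k\le Nr\Lambda$. This yields
\[
\J_{\tau f}\ge\pm\beta Nr\A(f)-C\Lambda^2-CNr\cdot r^\alpha\Lambda^{1+\alpha}.
\]
As $\E e^{\J_{\tau f}}=1$, we may take for $Y$ the maximum of $0$ and the two variables $\J_{\tau f}$.
\end{proof}

For $r$ of order one this bound is not small. We therefore do not obtain an equation for $m$. We can, however, show that $Q_E$ is almost constant near $E$. Put
\[
\Delta_N=\Re Q_E(E+iN^{-1/2}),\qquad\rho_N=\rho_N(E)=\pi^{-1}\sqrt{\max(-\Delta_N,0)}.
\]

\begin{proposition}\label{locallaw}
There is a constant $C_0\ge1$ such that the following holds for all $1\le p<\infty$, $N\ge C_0$ and $E\in I_0$.
\begin{enumerate}
\item $\|\Lambda(E,C_0/N)\|_p\le C_p$.
\item If $\Re z\in I_0$, $\Im z\ge C_0/N$ and $|z-E|\le1$, then
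\[
\|Q_E(z)-\Delta_N\|_p\le C_p\Big(\frac1{N\Im z}+\big(|z-E|+N^{-1/2}\big)^\alpha\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $1/N\le\eta\le2$ and $\kappa\in\{0,1\}$. Suppose that a complex function $f\in C^1(\R)$ satisfies
\begin{align}\label{decay}
|f(t)|+(\eta+|t-E|)|f'(t)|\le C\eta^\kappa(\eta+|t-E|)^{-1-\kappa}.
\end{align}
Fix $\chi\in C_c^\infty(I)$ which equals one on a neighborhood of $I_0$. The definition of $\A$ gives $|\A((1-\chi)f)|\le C\eta^\kappa$. By a smooth dyadic partition of unity, $\chi f=\sum_{k\ge0}f_k$, where $f_k$ vanishes for $|t-E|\ge r_k=2^{k+1}\eta$ and $|f_k'|\le C2^{-k\kappa}r_k^{-2}$. Only indices with $r_k\le C$ occur. We apply Lemma \ref{onescale} to the real and imaginary parts of each $f_k$ and sum. Since $\alpha<1$, we obtain
\begin{align}\label{summed}
|\A(f)|\le C\,\frac{\Lambda(E,\eta)^2+Y_f}{N\eta}+C\eta^{\alpha\kappa}\Lambda(E,\eta)^{1+\alpha},\qquad\|Y_f\|_p\le C_p.
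\end{align}

To prove (1), let $\Lambda=\Lambda(E,C_0/N)$ and $\eta_k=2^kC_0/N$. As $b$ is real,
\[
\eta^{-1}\mu_N([E-\eta,E+\eta])\le2\Im m(E+i\eta)\le2|Q_E(E+i\eta)|^{1/2}.
\]
The function $f_{E+i\eta}$ satisfies \eqref{decay} with $\kappa=0$. Thus \eqref{QA} and \eqref{summed} give
\[
\Lambda^2\le C+C\max_{k:\,\eta_k\le2}|Q_E(E+i\eta_k)|\le\frac C{C_0}\Lambda^2+C\Lambda^{1+\alpha}+C\sum_k2^{-k}Y_k,
\]
where $\|Y_k\|_p\le C_p$ and $C$ does not depend on $C_0$. The variable $\Lambda$ is finite. For $C_0$ large we can therefore absorb the first two terms and get $\Lambda^2\le C+C\sum_k2^{-k}Y_k$. This proves (1). By \eqref{summed} it also shows that $\|m(E+i\eta)\|_p\le C_p$ for $C_0/N\le\eta\le2$.

For (2), let $C_0/N\le\eta\le2$, $|z'-E|\le4\eta$ and $|\Im z'|\ge\eta$. Then $f_{E+i\eta}-f_{z'}$ satisfies \eqref{decay} with $\kappa=1$, and so
\begin{align}\label{step}
\|Q_E(E+i\eta)-Q_E(z')\|_p\le C_p\big((N\eta)^{-1}+\eta^\alpha\big).
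\end{align}
Now let $E'=\Re z$ and $\eta_*=|z-E|+N^{-1/2}$. We pass from $z$ to $E'+i\eta_*$ by dyadic steps, using \eqref{step} with center $E'$. With center $E$ we then pass to $E+i\eta_*$, by dyadic steps to $E+iN^{-1/2}$, and finally to $E-iN^{-1/2}$. The last step bounds the imaginary part of $Q_E(E+iN^{-1/2})$. The errors form geometric series. The change of center is needed only at the two ends of the first leg, and there
\[
|Q_E-Q_{E'}|\le C\eta_*^\alpha(1+|m|).
\]
Adding up, we obtain (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
We have $\Im m=|\Im\sqrt{Q_E}|$ on the upper half-plane, and $Q\mapsto|\Im\sqrt Q|$ is H\"older continuous of order $1/2$ on $\mathbb C$. Hence, for $C_0/N\le\eta\le1$,
\begin{align}\label{Imlaw}
\|\Im m(E+i\eta)-\pi\rho_N(E)\|_p\le C_p\big((N\eta)^{-1}+(\eta+N^{-1/2})^\alpha\big)^{1/2}.
\end{align}
Let $D_\eta$ be the Poisson integral of $\mu$ at height $\eta$. Letting $N\to\infty$ in \eqref{Imlaw}, we get $\|D_\eta(E)-D_{\eta/2}(E)\|_p\le C_p\eta^{\alpha/2}$ on $I_0$. The function $D_\eta$ has Lipschitz constant at most $\eta^{-2}$. Using a net of mesh $\eta^3$ and a large $p$, we find
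\[
\E\sup_{I_0}|D_\eta-D_{\eta/2}|\le C\eta^{\alpha/4}.
\]
So $D_{2^{-k}}$ converges uniformly on $I_0$ almost surely. As $I_0$ is arbitrary, $\mu$ has a continuous density on $I$.
\end{proof}

From now on $E_N\to E$, and $I_0$ contains $E$ in its interior. The quantities $b$, $Q$, $\Delta_N$, $\rho_N$ and $\Lambda=\Lambda(E_N,C_0/N)$ refer to the point $E_N$. By \eqref{Imlaw}, $(\mu_N,\rho_N)$ converges in distribution to $(\mu,\rho(E))$. Moreover,
\begin{align}\label{counts}
\xi_N([-R,R])\le R\Lambda\qquad(R\ge C_0).
\end{align}
Thus $\xi_N$ is tight and its counts have bounded moments of all orders. In particular, convergence in distribution implies vague convergence of the correlation measures. It remains to identify an arbitrary subsequential limit $(\mu,\rho(E),\xi)$ of $(\mu_N,\rho_N,\xi_N)$. At this stage $\xi$ might have multiple points.

\section{Stationarity of the Local Limits}\label{sec_trans}

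We let translations act on $\xi$ and leave $\mu$ fixed.

\begin{proposition}\label{stationary}
The law of $(\mu,\xi)$ is translation invariant. Almost every ergodic component has intensity $\rho(E)$.
\end{proposition}

\begin{proof}
Fix $s\in\R$ and $R\ge C_0$, and let $k$ be a large integer. Take a smooth $\psi_0$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and put
\[
\psi(y)=\psi_0\big(k^{-1}\log_2(|y|/R)\big),\qquad\psi(0)=1.
\]
Consider the shells $B_0=[-R,R]$ and $B_j=\{2^{j-1}R<|y|\le2^jR\}$, $j\ge1$. If $y\in B_j$ and $y'\in B_l$ with $j\le l$, then
\[
|\psi[y,y']|\le\frac{C(1+l-j)}{k2^lR},
\]
and $\psi[y,y']=0$ if $j>k$. By \eqref{counts},
\begin{align}\label{Hhalf}
\iint\psi[y,y']^2\,d\xi_N(y)\,d\xi_N(y')\le\frac{C\Lambda^2}{k^2}\sum_{j\le k}\sum_{l\ge j}2^{j-l}(1+l-j)^2\le\frac{C\Lambda^2}k.
\end{align}

Let $f(t)=sN^{-1}\psi(N(t-E_N))$. For $k$ and then $N$ large, $f\in C_c^1(I)$ and $|f'|\le1/2$. The first order terms cancel in $\J_f+\J_{-f}$. By \eqref{Hhalf} and \eqref{linear},
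\[
\J_f+\J_{-f}\ge-\frac{Cs^2\Lambda^2}k-C_{s,R,k}\Lambda^2N^{-\alpha}.
\]
The Hellinger affinity of the laws of $(\mathrm{id}+f)^{-1}x$ and $(\mathrm{id}-f)^{-1}x$ equals $\E e^{(\J_f+\J_{-f})/2}$. By Jensen's inequality it is at least $\exp(-Cs^2/k-o(1))$. The total variation distance of the two laws thus tends to zero as $N\to\infty$ and then $k\to\infty$.

On $[-R+|s|,R-|s|]$ the two maps translate $\xi_N$ by $-s$ and by $s$. They move each particle by $\O(1/N)$, which does not affect the limit of $\mu_N$. As $R$ is arbitrary, the translates of $(\mu,\xi)$ by $s$ and $-s$ have the same law. This proves the invariance.

For the second claim, take $\eta=v/N$ in \eqref{Imlaw}. The tails of the Poisson kernel are controlled by \eqref{counts}, so in the limit
\[
\E\,\Big|\frac1\pi\int\frac v{y^2+v^2}\,d\xi(y)-\rho(E)\Big|\le Cv^{-1/2}\qquad(v\ge C_0).
\]
By the ergodic theorem, the first term converges in $L^1$ to the intensity of the ergodic component as $v\to\infty$.
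\end{proof}

In particular, $\xi$ is empty on the event $\{\rho(E)=0\}$.

\section{Comparison of Conditioned Gases -- Proof of Theorem \ref{main} (2)}\label{sec_comp}

The argument has three steps. We first compare two gases of $K$ particles in convex potentials which are close to that of a uniform exterior charge. We then show that $K$ consecutive particles of \eqref{model}, conditioned on all others, form such a gas. Finally we use the Gaussian ensemble as a reference.

\subsection{Two gases in convex potentials}

Let $L=K+1$ and $d(t)=\min(t,L-t)$. A convex function $V\in C^1(0,L)$ is called \emph{admissible} if
\begin{align}\label{admissible}
\Big|V'(t)-\beta\log\frac t{L-t}\Big|\le\frac{K^{1/4}}{d(t)},\qquad0<t<L.
\end{align}
On the simplex $\{0<u_1<\dots<u_K<L\}$ put
\[
w_V(u)=\prod_{i<j}(u_j-u_i)^\beta\,e^{-\sum_iV(u_i)},\qquad Z_V=\int w_V,\qquad d\nu_V=Z_V^{-1}w_V\,du.
\]
We call $u$ \emph{regular} if $|u_i-i|\le K^{1/4}$ for all $i$. Fix $\ell\ge1$ and a compactly supported Lipschitz function $\varphi$ on $\R^\ell$, and let
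\[
G(u)=\frac1K\sum_{i=1}^{K-\ell}\varphi\big(\log(u_{i+1}-u_i),\dots,\log(u_{i+\ell}-u_{i+\ell-1})\big).
\]

\begin{lemma}\label{compare}
Let $\e>0$, and let $K$ be large in terms of $\e,\varphi,\beta$. Let $V,W$ be admissible, and let $A,B$ be Borel sets of regular configurations with $\nu_V(A)\ge1/K$ and $\nu_W(B)\ge1/K$. Then there are $u\in A$ and $v\in B$ with $|G(u)-G(v)|\le\e$.
\end{lemma}

\begin{proof}
To keep away from the endpoints, we use the contraction $St=(1-\delta)t+\delta L/2$ with $\delta=K^{-3}$. By \eqref{admissible}, $|V'(L/2)|\le1$. Convexity gives
\[
V(St)-V(t)\le\delta\big(V(L/2)-V(t)\big)\le\delta L.
\]
Consequently
\begin{align}\label{shrink}
\int_{SA}w_V\ge(1-\delta)^{\beta K^2+K}e^{-\delta KL}\int_Aw_V\ge\frac{Z_V}{2K},\qquad\text{and likewise}\quad\int_{SB}w_W\ge\frac{Z_W}{2K}.
\end{align}

Let $U=V-W$, so that $|U'|\le2K^{1/4}/d$. For regular $u$ we have $|Su_i-i|\le2K^{1/4}$ and $d(Su_i)\ge K^{-2}/2$. Hence $|U(Su_i)-U(i)|$ is at most $CK^{1/4}\log K$ if $d(i)\le4K^{1/4}$, and at most $CK^{1/2}/d(i)$ otherwise. With $U_0=\sum_iU(i)$ and $\omega=CK^{1/2}\log K$ it follows that
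\[
e^{U_0-\omega}\le w_W/w_V\le e^{U_0+\omega}\qquad\text{on }SA\cup SB.
\]
Using \eqref{shrink} on $SB$, we get $Z_V\ge e^{-U_0-\omega}Z_W/(2K)$. Using it on $SA$, we then get
\begin{align}\label{mass}
\nu_W(SA)\ge\frac{e^{U_0-\omega}Z_V}{2KZ_W}\ge\frac{e^{-2\omega}}{4K^2}.
\end{align}

Next define
\[
\gamma=\inf_{u'\in SA,\ v\in B}\ \sum_{i=1}^{K-1}\log\cosh\Big(\frac12\log\frac{u'_{i+1}-u'_i}{v_{i+1}-v_i}\Big).
\]
Every factor of $w_W$ is log-concave. For the nearest neighbor factors we use the identity $(s+t)/2=\sqrt{st}\,\cosh(\frac12\log(s/t))$. This gives
\[
w_W\Big(\frac{u'+v}2\Big)\ge e^{\beta\gamma}\sqrt{w_W(u')w_W(v)}\qquad(u'\in SA,\ v\in B).
\]
The Pr\'ekopa--Leindler inequality states that $\int F_0\ge(\int F_1\int F_2)^{1/2}$ for nonnegative measurable functions with $F_0((u'+v)/2)\ge(F_1(u')F_2(v))^{1/2}$. It yields $1\ge e^{2\beta\gamma}\nu_W(SA)\nu_W(B)$. By \eqref{mass}, $\gamma\le CK^{1/2}\log K$.

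Choose $u'=Su$ and $v$ for which the sum is at most $\gamma+1$. Since $\min(1,t^2)\le C\log\cosh(t/2)$, the Cauchy--Schwarz inequality gives $|G(Su)-G(v)|\le C_\varphi\sqrt{(\gamma+1)/K}$. Finally, $|G(Su)-G(u)|\le C_\varphi\delta$.
\end{proof}

\subsection{The conditional law of $K$ consecutive particles}

Label the points of $\xi_N$ as $\dots<y_{-1}<0\le y_0<y_1<\cdots$. If $y_L$ exists, put
\[
\lambda=\frac L{y_L-y_0},\qquad u_i=\lambda(y_i-y_0)\quad\text{for all }i,\qquad u=(u_1,\dots,u_K).
\]
Thus $u_0=0$ and $u_L=L$. The points with $i\notin\{1,\dots,K\}$ form the \emph{exterior}. Let $x^*$ be the configuration with the same exterior and with $u_i=i$ for $1\le i\le K$, and let $b^*=g_N(E_N;x^*)/\beta$. Define a convex function $V$ on $(0,L)$, up to a constant, by
\begin{align}\label{defV}
V'(t)=\beta\sum_{i\notin\{1,\dots,K\}}\frac1{u_i-t}+\frac{\beta b^*}\lambda.
\end{align}
It depends only on the exterior.

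Let $K$ be fixed and suppose that $y_L\le K^2$. By \eqref{linear} at the configuration $x^*$,
\[
\Phi_N(x)=\Phi_N(x^*)+\frac{\beta b^*}\lambda\sum_{i=1}^K(u_i-i)+\O_K(N^{-\alpha}).
\]
Hence, for $N$ large and on the event $\{y_L\le K^2\}$,
\begin{align}\label{conditional}
\PP(u\in\cdot\mid\text{exterior})\le2\nu_V.
\end{align}

\begin{lemma}\label{good}
Let $\mathcal G$ be the event that $y_L$ exists, $y_L\le K^2$, $V$ is admissible and $u$ is regular. For every $R>1$,
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\PP\big(\mathcal G^c\cap\{R^{-1}\le\rho_N\le R\}\big)=0.
\]
\end{lemma}

\begin{proof}
Constants may now depend on $R$. Let $v_0=C_0+1$ and
\[
\mathcal D=\{w:\ |\Re w|\le K^5,\ v_0\le\Im w\le K^5\}.
\]
The function $X(w)=Q(E_N+w/N)-\Delta_N$ is holomorphic. For $N$ large, Proposition \ref{locallaw} gives $\|X(w)\|_p\le C_p/\Im w$ within distance one of $\mathcal D$. By the mean value inequality on unit discs,
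\[
\E\sup_{\mathcal D}\big(\Im w\,|X(w)|\big)^p\le C_pK^{10}.
\]
Taking $p=220$, we see that $|X(w)|\le K^{1/20}/\Im w$ on $\mathcal D$ except with probability $\O(1/K)$. We assume this bound and $R^{-1}\le\rho_N\le R$, and show that $\mathcal G$ holds for $K$ and then $N$ large.

Put $s(w)=m(E_N+w/N)=\sum_i(y_i-w)^{-1}$. Then $X=(s+b-i\pi\rho_N)(s+b+i\pi\rho_N)$, and the second factor has modulus at least $\pi\rho_N$. Therefore
\begin{align}\label{micro}
|s(w)+b-i\pi\rho_N|\le CK^{1/20}/\Im w,\qquad w\in\mathcal D.
\end{align}

We deduce a counting estimate by Pleijel's classical argument. From
\[
\arctan\frac y{v_0}=\frac\pi2\operatorname{sgn}y-\frac{v_0y}{y^2+v_0^2}+\O\Big(\frac{v_0^2}{y^2+v_0^2}\Big)
\]
we obtain, for $-K^5\le a<a'\le K^5$,
\[
\xi_N([a,a'])=\frac1\pi\Im\int_{a+iv_0}^{a'+iv_0}s(w)\,dw+\O\big(|s(a+iv_0)|+|s(a'+iv_0)|\big).
\]
Deform the path into two vertical segments and a horizontal one at height $K^5$. By \eqref{micro},
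\begin{align}\label{discrepancy}
\big|\xi_N([a,a'])-\rho_N(a'-a)\big|\le CK^{1/20}\log K\le D:=K^{1/10}.
\end{align}
It follows that $y_L$ exists, that $y_L\le CK$, and that $\rho':=\rho_N/\lambda=1+\O(D/K)$. It also follows that $u_i=i+\O(D)$ for $1\le i\le K$. So $u$ is regular.

It remains to check \eqref{admissible}. Let $H=K^4$ and $\zeta=iK^2$. We first treat the distant particles. By \eqref{micro} at $w=y_0+\zeta/\lambda$,
\[
\Re\sum_i\frac1{u_i-\zeta}+\frac b\lambda=\O(DK^{-2}).
\]
The function $t\mapsto\Re(t-\zeta)^{-1}$ is odd and has total variation $\O(K^{-2})$. By \eqref{discrepancy}, the terms with $|u_i|\le H$ thus contribute $\O(DK^{-2})$. Furthermore, \eqref{micro} at $w=y_0+iH/\lambda$ shows that $\sum_{|u_i|>H}u_i^{-2}\le C/H$. In the remaining terms we may therefore replace $\zeta$ by any $t\in(0,L)$, at a cost $\O(K^2/H)$. Hence
\[
\sum_{|u_i|>H}\frac1{u_i-t}+\frac b\lambda=\O(DK^{-2}).
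\]
For the other exterior particles, \eqref{discrepancy} and an integration by parts give
\begin{align*}
\sum_{L\le u_i\le H}\frac1{u_i-t}&=\rho'\log\frac{H-t}{L-t}+\O\Big(\frac D{L-t}\Big),\\
\sum_{-H\le u_i\le0}\frac1{u_i-t}&=-\rho'\log\frac{H+t}t+\O\Big(\frac Dt\Big).
\end{align*}
We add the last three estimates, and use $|\log(t/(L-t))|\le L/d(t)$ and $|b-b^*|\le C(K/N)^\alpha$. The result is
\[
V'(t)=\beta\log\frac t{L-t}+\O\Big(\frac D{d(t)}\Big).
\]
So $V$ is admissible.
\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}

The Gaussian ensemble, given by $J=\R$ and $\Phi_N=\frac\beta4N\sum_ix_i^2$, satisfies (F) on $I=(-1,1)$. By \cite[Theorem 1]{VV}, its points $Nx_i$ converge in distribution to a process $\xi^\circ$ with law $\Sine(1/\pi)$. All the results above apply to this ensemble with $E=0$.

\begin{proof}[Proof of Theorem \ref{main} (2)]
We may assume that $\PP(\rho(E)>0)>0$, and we work on this event. By Proposition \ref{stationary}, $\xi$ has no point at the origin and has asymptotic density $\rho(E)$, almost surely. Label its points with multiplicity and define $\lambda$ and $u$ as before. Let $G_K(\xi)=G(u)$, where terms containing a zero gap are set to zero. As $K\to\infty$ we have $\lambda\to\rho(E)$. By the ergodic theorem, $G_K(\xi)$ converges almost surely to a limit $\Gamma$ which depends only on the ergodic component. It is the average per particle of $\varphi$, evaluated at the logarithms of $\ell$ consecutive gaps of that component, dilated to intensity one. Define $\Gamma^\circ$ from $\xi^\circ$ in the same way.

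We claim that $\Gamma$ and $\Gamma^\circ$ are almost surely equal to one and the same constant. Otherwise, after replacing $\varphi$ by $-\varphi$ if necessary, there are $c\in\R$, $\e,\delta>0$ and $R>\pi$ such that
\[
\PP\big(\Gamma>c+\e,\ R^{-1}<\rho(E)<R\big)>\delta,\qquad\PP(\Gamma^\circ<c-\e)>\delta.
\]
For large $K$ the same inequalities hold for $G_K(\xi)$ and $G_K(\xi^\circ)$. The functional $G_K$ is continuous at configurations which have no point at the origin and satisfy $y_L>y_0$. By the portmanteau theorem, the inequalities then also hold for the $N$-particle systems, with $\rho_N$ in place of $\rho(E)$, for large $N$ in our subsequence. By Lemma \ref{good}, if $K$ and then $N$ are large,
\[
\PP\big(\mathcal G\cap\{G(u)>c+\e\}\big)>\delta/2.
\]
By \eqref{conditional}, there is an admissible $V$ such that the set $A$ of regular configurations with $G>c+\e$ satisfies $\nu_V(A)\ge\delta/4$. In the same way, the Gaussian ensemble provides an admissible $W$ such that the set $B$ of regular configurations with $G<c-\e$ satisfies $\nu_W(B)\ge\delta/4$. For large $K$ this contradicts Lemma \ref{compare}, and the claim follows.

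We apply the claim to a countable dense family of functions $\varphi$, for every $\ell$. Since $\xi^\circ$ is simple, its gap distributions have full mass on $(0,\infty)^\ell$. The case $\ell=1$ thus shows that zero gaps have frequency zero in $\xi$, so $\xi$ is simple as well. Consequently, after dilation to intensity one, almost all ergodic components of $\xi$ and of $\xi^\circ$ have the same Palm distribution of the gap sequence. A stationary point process which is almost surely non-empty is determined by this distribution. Therefore $\Sine$ is ergodic, and almost every component of $\xi$ has law $\Sine(\rho(E))$. As $\mu$ is constant on each component, the theorem is proved.
\end{proof}

\section{Proofs of remaining statements}\label{sec_rest}

\begin{proof}[Proof of Corollary \ref{spacings}]
For $R\ge C_0$ and $E\in[a,a']$ let
\[
H_{N,R}(E)=\frac1R\sum_{i<N:\ 0\le N(x_i-E)\le R}\varphi(\tilde x_{i+1}-\tilde x_i).
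\]
By Proposition \ref{locallaw} (1), these variables are bounded in $L^2$, uniformly in $N$, $R$ and $E$. For the same reason, $\int_a^{a'}H_{N,R}(E)\,dE$ differs from the normalized sum in the corollary by $\O(R/N)$ in $L^1$.

If $\rho(E)=0$, then $H_{N,R}(E)\to0$ in $L^1$ by Theorem \ref{main}. Let $\rho(E)>0$. As $F'=\rho$ is continuous, $H_{N,R}(E)$ converges in distribution to
\[
\frac1R\sum_{0\le y_i\le R}\varphi\big(\rho(E)(y_{i+1}-y_i)\big),
\]
where the $y_i$ are the points of $\Sine(\rho(E))$. This process is ergodic, so the last expression tends to $\rho(E)\int\varphi\,dG_\beta$ in $L^1$ as $R\to\infty$. We integrate over $E$ and apply dominated convergence, first in $N$ and then in $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We take
\[
h(t)=-\sum_{j\ge2}a_j\cos(2\pi N_jt),\qquad a_j=\frac{\log^2N_j}{N_j}.
\]
Starting from $N_1=2$, the integers $N_j$ are chosen inductively, subject to $N_j\ge2N_{j-1}$, $a_jN_{j-1}^2\le2^{-j}$ and a further largeness condition below. Then $\sum_ja_jN_j^\gamma<\infty$ for every $\gamma<1$, so $h$ has the stated regularity. Put $\Theta=|N^{-1}\sum_le^{2\pi iNx_l}|^2$.

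Suppose that $N_2,\dots,N_{j-1}$ have been chosen. Let $P_N'$ be the gas in which $h$ is replaced by the sum of the terms with index less than $j$. It satisfies (F) on every bounded interval. We write $C_j$ for constants which depend on the earlier choices but not on $N$. We claim that for large $N$
\begin{align}\label{crystal}
P_N'(\Theta\ge1-20/j)\ge e^{-C_jN\log N}.
\end{align}

The density of $P_N'$ with respect to the gas with $h=0$ is at most $e^{C_jN^2}$. For the latter, scaling gives $\E\exp(\frac N2\sum_ix_i^2)\le e^{CN^2}$. Hence $\int t^2d\mu_N\le C_j$ with $P_N'$-probability tending to one. So there is $R_j$ such that $\mu_N([-R_j,R_j])\ge1-1/j$ with probability tending to one.

On each cell $[(k-\frac12)/N,(k+\frac12)/N)$ with $|k|\le(R_j+1)N$, let $T$ be the contraction towards $k/N$ by the factor $1/j$. Elsewhere let $T$ be the identity. Then $T$ is increasing and $|Tt-t|\le1/(2N)$. Moreover $|Ts-Tt|\ge\max(|s-t|/j,\,|s-t|-1/N)$, so that
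\[
\log\frac{|Ts-Tt|}{|s-t|}\ge-\frac{C_j}{1+N|s-t|}.
\]
Sum $(1+N|x_i-x_l|)^{-1}$ over all $l$ and all $x_i$ in the $k$-th cell. The result is at most $C_j\Lambda(k/N,C_0/N)^2\log N$. By Proposition \ref{locallaw} (1), the sum over all contracted cells has expectation at most $C_jN\log N$. The Jacobian of $T$ on $\R^N$ is at least $j^{-N}$, and $T$ changes the smooth part of the energy by at most $C_jN$. By Markov's inequality there is therefore a set $A$ with $P_N'(A)\ge1/2$ on which $\mu_N([-R_j,R_j])\ge1-1/j$ and for which $P_N'(TA)\ge e^{-C_jN\log N}$. On $TA$ we have
\[
\sqrt\Theta\ge(1-1/j)\cos(\pi/j)-1/j\ge1-10/j.
\]
This proves \eqref{crystal}.

Now let $N=N_j$. The $j$-th term of $h$ contributes $-\Theta N\log^2N$ to $\Phi_N$, and all later terms together contribute at most $1$ in absolute value. By \eqref{crystal},
\[
P_N(\Theta\le1-21/j)\le\exp\big(2+C_jN\log N-j^{-1}N\log^2N\big).
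\]
We choose $N_j$ so large that \eqref{crystal} holds and the right-hand side is at most $1/j$. Then $\Theta\to1$ in probability along $N_j$.
\end{proof}

\end{document}
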